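\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\Mct}{\mathcal{M}^{\mathrm{ct}}_g}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Xcal}{\mathcal{X}}
\newcommand{\Ohat}{\widehat{\mathcal{O}}}
\newcommand{\bfk}{\mathbf{k}}
\renewcommand{\H}{\mathrm{H}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\Inv}{\mathrm{Inv}}
\newcommand{\gr}{\mathrm{gr}}
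\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\std}{\mathrm{std}}

\begin{document}
\title[Modular forms and cohomological invariants]{Cohomological invariants of moduli of curves from modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using modular forms of level one we show that, over an algebraically closed field of characteristic zero and for every $\ell\geq 2$, the moduli stacks of smooth and of compact type curves of genus $g$ have at least $g^{(1-o(1))g}$ independent mod $\ell$ cohomological invariants of degree $3g-3$, and at least one if $g\geq 29$. For $\ell=2$ the same holds over the real numbers. Over an algebraically closed field of characteristic zero, the stack of principally polarized abelian varieties has nonconstant mod $\ell$ invariants of degree $4g-6$ if $g\geq 9$, and at least $g^{(1/4-o(1))g^2}$ independent invariants in all.
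\end{abstract}
\maketitle

\section*{Introduction}

Jaramillo Puentes and Pirisi \cite[Thm.~2]{JP} proved that over $\RR$, for $g\geq3$, the stack $\Mct$ of compact type curves has three independent mod $2$ cohomological invariants, of degrees $0$, $2^{g-2}$ and $2^{g-1}$. They also found two, of degrees $0$ and $2^{g-1}$, on the stack $\Acal_g$ of principally polarized abelian varieties. Their classes come from theta characteristics and $2$-torsion points. For $g\geq 6$ the nonconstant classes on $\Mct$ vanish over $\CC$, as their degrees exceed $3g-3$. In genus three more is known: the Brauer group is computed in \cite{DLP2}, and Di Lorenzo \cite{DL} found mod $2$ invariants of degrees $2,3,4$ and $6$. These results suggest three questions:
\begin{enumerate}
\item In higher genus, do $\Mct$ and $\Acal_g$ have nonconstant invariants over an algebraically closed field, and with coefficients other than $\ZZ/2\ZZ$?
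\item Does the number of independent invariants grow with $g$, and how fast?
\item Is this number finite?
\end{enumerate}

In characteristic zero we answer the first question for all coefficients and all but finitely many $g$, and we show that the growth in the second is faster than exponential. Write $\K_\ell$ for Milnor K-theory modulo $\ell$. We call $h$ invariants \emph{independent} if they generate a group $(\ZZ/\ell\ZZ)^h$ containing no nonzero constant.

\begin{maintheorem}\label{thm:abelian}
Let $\bfk$ be an algebraically closed field of characteristic zero and let $\ell\geq2$. Then:
\begin{enumerate}
\item for every $g\geq 9$ the group $\Inv^{4g-6}(\Acal_g,\K_\ell)$ has an element of order $\ell$;
\item if $r=4\lfloor g/8\rfloor$ and $d=rg-\binom r2$, then $\Inv^d(\Acal_g,\K_\ell)$ contains at least $g^{(1/4-o(1))g^2}$ independent invariants.
\end{enumerate}
\end{maintheorem}

\begin{maintheorem}\label{thm:curves}
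Let $\bfk$ be an algebraically closed field of characteristic zero and $\ell\geq 2$, or let $\bfk=\RR$ and $\ell=2$. Then $\Inv^{3g-3}(\Mct,\K_\ell)$ contains $T(g)$ independent invariants, where:
\begin{enumerate}
\item $T(g)\geq 1$ if $g=11+4a+7b$ with integers $a,b\geq0$, and hence if $g\geq29$;
\item $T(g)\geq g^{(1-o(1))g}$.
\end{enumerate}
Their restrictions to $\Mcal_g$ are also independent.
\end{maintheorem}

The numbers $T(g)$ and the terms $o(1)$, for $g\to\infty$, do not depend on $\bfk$ or $\ell$. All these invariants are induced by \'etale cohomology classes with coefficients in a twist of $\QQ/\ZZ$. The classes are not supported on any divisor, and in particular they are not algebraic.

Both proofs have two steps. First we show that every logarithmic $d$-form accounts for a copy of $\QQ/\ZZ$ among the invariants of degree $d$. The idea of using $p$-adic Hodge theory to detect classes at the generic point is due to Bloch and Esnault \cite{BE}, who assume ordinary reduction. Farb, Kisin and Wolfson \cite[Thm.~4 and Sec.~2.2]{FKW} obtain a bound of this kind for mod $p$ cohomology when $p>d+2$ is a prime of unramified good reduction. To reach all primes, and $p=2$ in particular, we treat all powers of $p$ at once and then divide classes by means of the norm residue theorem, as in \cite{CTV}.

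The second step is to produce the forms. We start with $\Acal_g$, where they are the theta series of Freitag and Weissauer \cite{Fre,Wei} and we only have to count them. On $\Mct$ we obtain them from stable graphs whose genus one vertices carry cusp forms. Graphs with one such vertex, of weight $12$ or $16$, and with trivalent rational vertices attached to it, occur in \cite{PW,CLPW}. We allow any number of decorated vertices, and we use a theorem of Petersen \cite{Pet} to show that the edges between them impose no condition.

We do not settle the third question, and our method says nothing in positive characteristic. We do not know whether the exponents are optimal; for comparison, the Euler characteristic of $\Mcal_g$ has absolute value $g^{(2+o(1))g}$ \cite{HZ}. Over an algebraically closed field our notion of independence is the one in \cite{JP}. Over $\RR$ it is weaker, since our classes are killed by $\{-1\}$, and it bounds the number of generators of the module of invariants (Cor.~\ref{cor:real}). Unlike \cite{JP}, we make no claim about the hyperelliptic locus.

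\subsection*{Notation}
All fields have characteristic zero. The letter $p$ denotes a prime and $\CC_p$ the completed algebraic closure of $\QQ_p$, and we fix an embedding $\Qbar\subset\CC_p$. We write $A_\ell$ for the $\ell$-torsion of an abelian group $A$.

The letter $\Xcal$ denotes a stack $[Y/G]$, where $Y$ is a smooth quasi-projective variety over $\QQ$ and $G$ is a finite group. Both $\Acal_g$ and $\Mct$ have this form, by means of level three structures and \cite[Thm.~1.13]{DM}. For a stack over $\QQ$ we abbreviate $\H^d(\Xcal_{\Qbar},\QQ_p)$ to $\H^d(\Xcal)$. For a smooth proper stack, $\H^{i,j}$ stands for $\H^j(\Omega^i)$.

\section{Preliminaries}

\subsection{Cohomological invariants}\label{sec:inv}
We refer to \cite{Pir} and \cite[Sec.~2]{DLP1} for the general theory. An element of $\Inv^d(\Xcal_\bfk,\K_\ell)$ assigns a class in $\K_\ell^d(F)=\H^d(F,\mu_\ell^{\otimes d})$ to each point of $\Xcal$ over a field $F/\bfk$, compatibly with field extensions and specializations. For $d\geq1$ we write $\Inv^d(\Xcal_\bfk,\QQ/\ZZ)$ for the invariants with values in $\H^d(F,\QQ/\ZZ(d-1))$.

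An \'etale cohomology class induces an invariant, and the class is called \emph{negligible} if this invariant is zero. Restriction to a dense open substack is injective on invariants. Hence classes supported on a divisor are negligible, and so are the classes of cycles of positive codimension.

By the norm residue theorem \cite{Voe}, the group $\H^{d-1}(F,\QQ/\ZZ(d-1))$ equals $\K^{d-1}_{\rm Mil}(F)\otimes\QQ/\ZZ$, so it is divisible. Therefore
\begin{equation}\label{eq:BK}
\H^d(F,\mu_\ell^{\otimes(d-1)})=\H^d(F,\QQ/\ZZ(d-1))_\ell .
\end{equation}
If $\bfk$ is algebraically closed, or if $\ell=2$, this gives
\begin{equation}\label{eq:torsion}
\Inv^d(\Xcal_\bfk,\K_\ell)\simeq\Inv^d(\Xcal_\bfk,\QQ/\ZZ)_\ell .
\end{equation}

\subsection{Infinitely negligible classes}
Let $\bfk$ be algebraically closed or equal to $\RR$, so that $\H^d(\Xcal_\bfk,\ZZ_p(d-1))$ is a finitely generated $\ZZ_p$-module. We call an element $x$ of it \emph{infinitely negligible} if $x \bmod p^m$ is negligible for every $m$. Let
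\[\N^d(\Xcal_\bfk)\subset \H^d(\Xcal_\bfk,\QQ_p(d-1))\]
be the span of these elements.

\begin{lm}\label{lm:corank}
Let $h$ be the codimension of $\N^d(\Xcal_\bfk)$. Then $\Inv^d(\Xcal_\bfk,\QQ/\ZZ)$ has a subgroup $(\QQ_p/\ZZ_p)^h$, whose elements are induced by \'etale cohomology classes.
\end{lm}
\begin{proof}
Put $H=\H^d(\Xcal_\bfk,\QQ_p(d-1))$ and $N=\N^d(\Xcal_\bfk)$, and consider
\[\gamma\colon H\to \H^d(\Xcal_\bfk,\QQ_p/\ZZ_p(d-1))\to\Inv^d(\Xcal_\bfk,\QQ/\ZZ).\]
For an integral class $x$, formula \eqref{eq:BK} shows that $\gamma(x/p^m)=0$ if and only if $x\bmod p^m$ is negligible. So $N$ is the largest $\QQ_p$-subspace of $\ker\gamma$. The $\ZZ_p$-submodule $(\ker\gamma)/N$ of $H/N$ then contains a lattice and contains no line, so it is a lattice. Thus the image of $\gamma$ is isomorphic to $(\QQ_p/\ZZ_p)^h$.
\end{proof}

Define $\N^d(\Xcal)\subset\H^d(\Xcal)$ by $\N^d(\Xcal)(d-1)=\N^d(\Xcal_{\Qbar})$. This subspace is stable under $\Gal(\Qbar/\QQ)$, and we set
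\[Q^d(\Xcal)=\H^d(\Xcal)/\N^d(\Xcal).\]

\begin{lm}\label{lm:field}
Let $h$ be as in Lemma \ref{lm:corank}. If $\bfk$ is algebraically closed, then $h=\dim Q^d(\Xcal)$. If $\bfk=\RR$, then $h$ is at least the dimension of the subspace of $Q^d(\Xcal)$ on which complex conjugation acts by $(-1)^{d-1}$.
\end{lm}
\begin{proof}
Let $\bfk\supset\Qbar$ be algebraically closed. Cohomology does not change under this extension, and negligible classes remain negligible. For the converse it suffices to see that, for any field $F\supset\Qbar$, the cohomology of $F$ injects into that of the fraction field of $F\otimes_{\Qbar}\bfk$. A class in the kernel vanishes on a dense open subset of $Z_F$, for some variety $Z$ over $\Qbar$. This subset has an $F$-point, because $Z(\Qbar)$ is dense in $Z_F$, so the class is zero.

The space $\H^d(\Xcal_\RR,\QQ_p(d-1))$ is the fixed space of complex conjugation in $\H^d(\Xcal_\CC,\QQ_p(d-1))$, and $\N^d(\Xcal_\RR)\subset\N^d(\Xcal_\CC)$. This proves the second assertion.
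\end{proof}

\subsection{Hodge--Tate weights}\label{sec:HT}
For a $p$-adic representation $V$ of $\Gal(\Qbar/\QQ)$ put
\[\gr^jV=(V\otimes_{\QQ_p}\CC_p(j))^{\Gal(\Qbar_p/\QQ_p)}.\]
If this is nonzero we call $j$ a \emph{Hodge--Tate weight} of $V$; thus $\QQ_p(-1)$ has Hodge--Tate weight $1$. All our representations are Hodge--Tate, and on these $\gr^j$ is exact.

Let $\overline Y$ be a smooth $G$-equivariant compactification of $Y$ whose boundary $D$ has simple normal crossings. Let $\Ohat$ be the completed structure sheaf on the pro-Kummer \'etale site of $(\overline Y,D)_{\CC_p}$, and let $\mu$ be the projection to the analytic site. By the work of Diao, Lan, Liu and Zhu (\cite[Thms.~4.6.1 and 6.2.1]{DLLZ1}, \cite[Sec.~3]{DLLZ2}), which extends that of Scholze \cite{Sch}, we have
\[\H^d(Y)\otimes\CC_p=\H^d(\overline Y_{\CC_p},\Ohat),\qquad R^j\mu_*\Ohat=\Omega^j(\log D)(-j),\]
and the Leray spectral sequence for $\mu$ gives the Hodge--Tate decomposition
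\[\gr^j\H^d(Y)=\H^{d-j}(\overline Y,\Omega^j(\log D))\otimes\QQ_p.\]
In particular $\dim\gr^d\H^d(\Xcal)$ equals
\[h^d(\Xcal):=\dim\H^0(\overline Y,\Omega^d(\log D))^G.\]
We will use two properties of the edge map
\[\pi\colon\H^d(Y)\otimes\CC_p\to\H^0(\overline Y,\Omega^d(\log D))\otimes\CC_p(-d),\]
both of which follow from its construction:
\begin{enumerate}
\item the kernel of $\pi$ is a sum of copies of $\CC_p(-j)$ with $j<d$;
\item if $U\subset Y_{\CC_p}^{\rm an}$ is an open affinoid, then $\pi(x)|_U$ is the image of $x$ in the pro-\'etale cohomology group $\H^d(U,\Ohat)=\Omega^d(U)(-d)$.
\end{enumerate}
We also use the Hodge--Tate decomposition of the smooth proper stacks $\Mbar_{g,m}$. It identifies $\gr^j\H^d$ with $\H^{j,d-j}\otimes\QQ_p$, compatibly with permutations of the markings.

\subsection{Pointed curves of genus one and two}\label{sec:lowgenus}
By an \emph{eigenform} we mean a normalized cuspidal Hecke eigenform for $\mathrm{SL}_2(\ZZ)$. Eigenforms exist in weight $12$ and in all even weights $k\geq16$, and there are more than $k/12-2$ of them in even weight $k$.

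An eigenform $f$ of weight $k$ has a two-dimensional Galois representation $\rho_f$ over $\Qbar_p$. It is pure of weight $k-1$, its Hodge--Tate weights are $0$ and $k-1$, and complex conjugation acts on it with eigenvalues $1$ and $-1$. Its image is Zariski dense in $\mathrm{GL}_2$ \cite{Rib}.

Let $\std_m$ be the standard representation of ${\rm S}_m$, of dimension $m-1$. The Eichler--Shimura isomorphism gives the following facts; see \cite{CF} and \cite[Sec.~2]{CLP}.
\begin{enumerate}
\item For $m\geq2$ the sign-isotypic part of $\H^m(\Mbar_{1,m})\otimes\Qbar_p$ is $\bigoplus_f\rho_f$, where $f$ runs over the eigenforms of weight $m+1$.
\item For $k\geq1$ the representation $\H^{k,0}(\Mbar_{1,m})$ of ${\rm S}_m$ is a sum of copies of $\bigwedge^{k-1}\std_m$.
\end{enumerate}
By (2), Serre duality and Hodge symmetry,
\begin{equation}\label{eq:hook}
\H^{m+1,1}(\Mbar_{1,m+1})\ \text{ is a sum of copies of }\ \std_{m+1}\otimes\mathrm{sgn}.
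\end{equation}

Let $\VV_{a,b}$ be the local system on $\Acal_2$ of highest weight $(a,b)$, which is pure of weight $a+b$. Suppose that $a+b$ is even and positive. Petersen \cite[Thm.~2.1]{Pet} proved that $\H^i_c(\Acal_2,\VV_{a,b})$ vanishes for $i>4$ and is a sum of copies of $\QQ_p(-b-2)$ for $i=4$. By duality, $\H^0(\Acal_2,\VV_{a,b})$ and $\H^2(\Acal_2,\VV_{a,b})$ are sums of Tate twists of $\QQ_p$. This also holds for $a=b=0$, as $\H^\bullet(\Acal_2)=\QQ_p\oplus\QQ_p(-1)$.

\begin{lm}\label{lm:genus2}
If $k>0$ is even, then $\H^{k,0}(\Mbar_{2,m})=0$ for all $m$.
\end{lm}
\begin{proof}
Holomorphic forms inject into the cohomology of a dense open substack. So it is enough to show that all constituents of the lowest weight part $W_k\H^k(\Mcal_{2,m})$ are isomorphic to $\QQ_p(-k/2)$.

This part is a quotient of $W_k\H^k(\mathcal C^m)$, where $\mathcal C^m\supset\Mcal_{2,m}$ is the $m$-th fiber power of the universal curve over $\Mcal_2$. By the Leray spectral sequence, its constituents occur in groups $\H^i(\Mcal_2,\VV_{a,b})(-j)$ with $i+a+b+2j=k$. Such a group vanishes if $a+b$ is odd, because of the hyperelliptic involution. It also vanishes if $i>3$, because the coarse space of $\Mcal_2$ is an affine threefold. Hence $i$ is $0$ or $2$.

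Finally, $\Mcal_2$ is a dense open substack of $\Acal_2$. So the part of lowest weight $k$ of the group is a quotient of that of $\H^i(\Acal_2,\VV_{a,b})(-j)$, which is a sum of Tate twists.
\end{proof}

\section{Invariants from logarithmic forms}

\subsection{A test field}
Let $R=\CC_p\langle t_1^{\pm1},\ldots,t_n^{\pm1}\rangle$, let $\TT$ be the affinoid with ring of functions $R$, and let $K$ be the completion of the fraction field of $R$ for the Gauss norm. In the next lemma, cohomology with coefficients in $\ZZ_p$ or $\Ohat$ is pro-\'etale, and $d\geq1$.

\begin{lm}\label{lm:gauss}
If $x\in\H^d(\TT,\ZZ_p)$ maps to zero in $\H^d(K,\ZZ/p^m\ZZ)$ for all $m$, then $x$ maps to zero in $\H^d(\TT,\Ohat)$.
\end{lm}
\begin{proof}
The field $K$ contains all roots of unity. By the norm residue theorem, the inverse system $\H^{d-1}(K,\ZZ/p^m\ZZ)$ therefore has surjective transition maps. It follows that
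\[\H^d(K,\ZZ_p)=\varprojlim_m\H^d(K,\ZZ/p^m\ZZ).\]
So $x$ vanishes in $\H^d(K,\ZZ_p)$, and hence in $\H^d(K,\Ohat)$. It remains to show that $\H^d(\TT,\Ohat)\to\H^d(K,\Ohat)$ is injective.

Let $R_\infty$ and $K_\infty$ be obtained from $R$ and $K$ by adjoining all $p$-power roots of the $t_i$ and completing. Both are perfectoid, and both define pro-\'etale covers with group $\Delta\simeq\ZZ_p^n$. Thus our map is the map of continuous cohomology groups
\[\H^d(\Delta,R_\infty)\to\H^d(\Delta,K_\infty).\]
By \cite[Lemma 5.5]{Sch} the source equals $\H^d(\Delta,R)=\bigwedge^dR^n$, which injects into $\H^d(\Delta,K)=\bigwedge^dK^n$. The monomials $t^a$, for $a\in(\ZZ[1/p]\cap[0,1))^n$, form an orthonormal basis of $K_\infty$ over $K$, and they are eigenvectors for $\Delta$. So $K$ is a $\Delta$-equivariant topological direct summand of $K_\infty$, and $\H^d(\Delta,K)$ injects into $\H^d(\Delta,K_\infty)$.
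\end{proof}

\subsection{The lower bound}

\begin{prop}\label{prop:HT}
For every prime $p$ and every $d\geq1$ we have $\gr^d\N^d(\Xcal)=0$.
\end{prop}
\begin{proof}
Pullback embeds $\N^d(\Xcal)$ into $\N^d(Y)$, so we may assume that $\Xcal=Y$. Let $x$ be infinitely negligible.

As $Y$ is smooth, each connected component of $Y^{\rm an}_{\CC_p}$ has an open subset isomorphic to a closed polydisc, and hence one isomorphic to $\TT$. This gives a $K$-point of $Y$, at which every $x\bmod p^m$ vanishes. By Lemma \ref{lm:gauss} and property (2) in Sec.~\ref{sec:HT}, the form $\pi(x)$ vanishes on $\TT$, and therefore on the whole component.

Thus $\N^d(Y)\otimes\CC_p\subset\ker\pi$, and we conclude by property (1).
\end{proof}

\begin{cor}\label{cor:forms}
If $\bfk$ is algebraically closed and $\ell\geq2$, then $\Inv^d(\Xcal_\bfk,\K_\ell)$ contains $h^d(\Xcal)$ independent invariants.
\end{cor}
\begin{proof}
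For every $p$ we have $\dim Q^d(\Xcal)\geq\dim\gr^dQ^d(\Xcal)=h^d(\Xcal)$. Apply Lemmas \ref{lm:corank} and \ref{lm:field} to the primes dividing $\ell$, and use \eqref{eq:torsion}. There are no nonzero constants in positive degree.
\end{proof}

\section{Abelian varieties}

\subsection{Theta series}
Fix a positive multiple $r$ of $4$ with $2r\leq g$, and put
\[m=g+1-r,\qquad d=rg-\binom r2,\qquad V=\CC^g.\]
For a complex vector space $W$, let $P(W)\subset(\bigwedge^rW)^{\otimes m}$ be the span of the tensors $(w_1\wedge\dots\wedge w_r)^{\otimes m}$. Then $P(V)$ is the irreducible representation of $\mathrm{GL}(V)$ of highest weight $(m^r,0^{g-r})$.

The monomials $e_ie_j$ with $i\leq r$ and $i\leq j$ span a subspace of $\Sym^2V$ of dimension $d$ which is stable under upper triangular matrices. Their wedge product is therefore a highest weight vector, and its weight is $((g+1)^r,r^{g-r})$. Hence
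\begin{equation}\label{eq:weight}
P(V)\otimes{\det}^r\subset\textstyle\bigwedge^d\Sym^2V.
\end{equation}

Let $L$ be a positive definite even unimodular lattice of rank $2r$. Let $U(L)\subset P(L\otimes\CC)$ be the span of the tensors $(a_1\wedge\dots\wedge a_r)^{\otimes m}$ such that $\langle a_i,a_j\rangle=0$ for all $i,j$. A tuple $x\in L^g$ has a Gram matrix $(\langle x_i,x_j\rangle)$, which we call $\mathrm{Gram}(x)$, and it defines a linear map
\[x^*\colon L\otimes\CC\to V,\qquad y\mapsto(\langle x_j,y\rangle)_j.\]
For $u\in U(L)$ and $\tau$ in the Siegel upper half space, put
\[\Theta_{L,u}(\tau)=\sum_{x\in L^g}P(x^*)u\cdot e^{\pi i\,\mathrm{tr}(\mathrm{Gram}(x)\tau)}.\]

The function $x\mapsto P(x^*)u$ is polynomial and $\mathrm{GL}(V)$-equivariant. It is pluriharmonic, because for a generator $u$ it depends only on the products $\langle x_j,a_i\rangle$ and the $a_i$ span a totally isotropic subspace. By the transformation formula for theta series with pluriharmonic coefficients \cite{Fre}, the series $\Theta_{L,u}$ is a modular form for $\mathrm{Sp}_{2g}(\ZZ)$ of weight $P(V)\otimes\det^r$.

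On a smooth toroidal compactification, the logarithmic cotangent bundle is the symmetric square of the Hodge bundle, and modular forms extend over the boundary by Koecher's principle \cite[IV.5 and V.1]{FC}. So by \eqref{eq:weight} the series $\Theta_{L,u}$ is a logarithmic $d$-form on $\Acal_g$.

\begin{lm}\label{lm:theta}
We have $h^d(\Acal_g)\geq\sum_L\dim U(L)^{\mathrm O(L)}$, where $L$ runs over the isometry classes of positive definite even unimodular lattices of rank $2r$.
\end{lm}
\begin{proof}
Suppose that $\sum_L\Theta_{L,u_L}=0$, where each $u_L$ is $\mathrm O(L)$-invariant. Fix $L$, and let $x\in L^g$ consist of a basis of $L$ followed by zeros. If a tuple in another lattice $L'$ has the same Gram matrix, then it spans a unimodular sublattice of full rank, so $L'\simeq L$. The tuples in $L$ with this Gram matrix are the images of $x$ under $\mathrm O(L)$. Hence the Fourier coefficient of the sum at $\mathrm{Gram}(x)$ is
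\[|\mathrm O(L)|\cdot P(x^*)u_L.\]
Since $x^*$ is injective, we get $u_L=0$.
\end{proof}

\subsection{Counting the invariants}
The first part of the next proof uses triality for the lattice $E_8$, as in \cite[Ch.~5]{CL}.

\begin{proof}[Proof of Theorem \ref{thm:abelian}]
By Cor.~\ref{cor:forms} it suffices to bound the sum in Lemma \ref{lm:theta}.

For (1) take $r=4$ and $L=E_8$, so that $d=4g-6$ and $m=g-3$. Let $W=\mathrm O(L)$ be the Weyl group and $W^+$ its rotation subgroup. The space $U(L)$ is the sum of the irreducible representations $U^\pm$ of $\mathrm{SO}_8$ of highest weights $(m,m,m,\pm m)$. A reflection exchanges them, so
\[U(L)^W\simeq(U^+)^{W^+}\simeq(U^-)^{W^+}.\]
Moreover, $U^+$ and $U^-$ are the spaces of harmonic polynomials of degree $2m$ on the two half-spin representations.

Identify $L$ with Coxeter's order in the octonions \cite{Cox}, so that the roots are the elements of norm one. The Clifford algebra acts on pairs of octonions by $u\cdot(y,z)=(uz,\bar uy)$. So the product of the reflections in two roots $u,v$ has a lift which acts on one half-spin representation by $y\mapsto u(\bar vy)$. This map is an isometry of $L$, so it lies in $W$. Such products generate $W^+$. Hence $\dim U(L)^W$ is at least the dimension of the space of $W$-invariant harmonic polynomials of degree $2m$.

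The degrees of $W$ are $2,8,12,14,18,20,24,30$. So this last dimension is the number of partitions of $m$ with parts in $\{4,6,7,9,10,12,15\}$. It is positive for $m=6,7,8,9$, and therefore for all $m\geq6$.

For (2) take $r=4\lfloor g/8\rfloor$. The element $-1$ acts trivially on $U(L)\neq0$, because $r$ is even. So every lattice with $\mathrm O(L)=\{\pm1\}$ contributes to the sum. The total mass is
\[M_r=\sum_L\frac1{|\mathrm O(L)|}=\frac{|B_r|}{2r}\prod_{j=1}^{r-1}\frac{|B_{2j}|}{4j},\]
where the $B_j$ are the Bernoulli numbers. By a theorem of Bannai \cite{Ban}, the proportion of the mass coming from lattices with $\mathrm O(L)=\{\pm1\}$ tends to $1$ as $r\to\infty$. So for large $r$ there are at least $M_r$ such lattices. Since $\log|B_{2j}|\sim2j\log j$, we have
\[\log M_r\sim r^2\log r\sim\tfrac14g^2\log g.\qedhere\]
\end{proof}

\section{Curves of compact type}

\subsection{Test graphs}
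In a stable graph, call a vertex \emph{elliptic} if it has genus one, and a \emph{tripod} if it has genus zero and valence three. Write $n_v$ for the valence of $v$. A \emph{test graph} is a connected stable graph without legs, together with an eigenform $f_v$ of weight $n_v+1$ for each elliptic vertex $v$, such that:
\begin{enumerate}
\item every vertex is elliptic or a tripod;
\item there are no loops and no bridges, and two elliptic vertices are joined by at most one edge;
\item the three edges of a tripod end at the same elliptic vertex, or else two of them end at an elliptic vertex and the third ends at an elliptic vertex adjacent to it;
\item every automorphism preserving the labels $f_v$ fixes all elliptic vertices.
\end{enumerate}
Note that $n_v$ is odd for every elliptic vertex. Let $T(g)$ be the number of isomorphism classes of test graphs of genus $g$.

\begin{lm}\label{lm:small}
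If $g=11+4a+7b$ with $a,b\geq0$, then $T(g)\geq1$. This applies to every $g\geq29$.
\end{lm}
\begin{proof}
Take a path of elliptic vertices $v_0,\ldots,v_b$. For each $i<b$ add a tripod with one edge to $v_i$ and two edges to $v_{i+1}$. Now $v_i$ has valence $2$ or $5$ for $i<b$, and $v_b$ has valence $0$ or $3$. Add tripods with three edges to the same vertex until $v_i$ has valence $11$ for $i<b$ and $v_b$ has valence $15+6a$. Label the vertices by eigenforms of weights $12$ and $16+6a$.

Every edge lies on a triangle or is parallel to another edge, so there are no bridges. An automorphism fixes $v_b$, and hence the whole path. There are $3b+5+2a$ tripods, so the genus is $b+1+2(3b+5+2a)=11+4a+7b$. Finally, every integer $\geq18$ has the form $4a+7b$.
\end{proof}

\begin{lm}\label{lm:large}
We have $T(g)\geq g^{(1-o(1))g}$.
\end{lm}
\begin{proof}
We use graphs without tripods, whose genus is the number of edges plus one.

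Fix an even $t\geq30$, and let $B$ be the complete multipartite graph with parts of sizes $1,3,\ldots,2t-1$. It has $t^2$ vertices, and a vertex in the part of size $j$ has odd valence $t^2-j$. Since $(t^2-2t+2)/12-2\geq2t-1$, we can label the vertices by pairwise distinct eigenforms of the required weights. Let $v_0$ be the vertex in the part of size one, and let $e$ be the number of edges of $B$.

For large $g$ write $g-1=me+s$ with $3\leq s<e+3\leq m$. Choose a spanning tree of $B$, and orient the remaining $b=e-t^2+1$ edges. Permutations $\sigma_1,\ldots,\sigma_b\in{\rm S}_m$ then define an $m$-sheeted covering of $B$, trivialized over the tree. We take $\sigma_1=(1\,2)$ and $\sigma_2=(1\,2\,\cdots\,m)$, and leave the others arbitrary. The covering is connected and has no loops or multiple edges. It has no bridges, since every edge of $B$ lies on a cycle and the preimage of a cycle is a union of cycles.

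Join the first $s$ vertices above $v_0$ by a new cycle, and label them by a fixed eigenform of weight $t^2+2$. This weight does not occur on $B$. Give every other vertex the label of its image. The result has $g-1$ edges.

The labels determine the map to $B$ on vertices, and the new edges are those contained in a fiber. So an isomorphism between two of these labeled graphs is an isomorphism of coverings of $B$. It is given by an element of ${\rm S}_m$ conjugating one tuple $(\sigma_i)$ to the other. This element commutes with the generators $\sigma_1,\sigma_2$ of ${\rm S}_m$, so it is trivial. We have thus obtained $(m!)^{b-2}$ distinct test graphs, and
\[\liminf_{g\to\infty}\frac{\log T(g)}{g\log g}\geq\frac{b-2}{e}=1-\frac{t^2+1}{e}.\]
As $e\geq t^2(t-1)^2/2$, the right hand side tends to $1$ as $t\to\infty$.
\end{proof}

\subsection{The weight spectral sequence}
From now on $n=3g-3$, and we extend coefficients to $\Qbar_p$. The stack $\Mct$ is the complement in $\Mbar_g$ of a normal crossings divisor, whose local branches correspond to the nonseparating nodes. Its weight spectral sequence \cite{Del} is
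\[E_1^{-r,k+r}=\bigoplus_\Gamma\bigl(\H^{k-r}(\Mbar_\Gamma)\otimes\det E(\Gamma)\bigr)_{\Aut\Gamma}(-r)\ \Longrightarrow\ \H^k(\Mct).\]
Here $\Gamma$ runs over the stable graphs of genus $g$ with $r$ edges and no bridges. We write $\Mbar_\Gamma=\prod_v\Mbar_{g_v,n_v}$, and $\det E(\Gamma)$ is the sign of the action on edges. The differential $d_1$ is the signed sum, over the edges $e$, of the Gysin maps of $\Mbar_\Gamma\to\Mbar_{\Gamma/e}$. The sequence is Galois equivariant and degenerates at $E_2$.

Let $\Gamma$ be a test graph with $r$ edges. In the sums and products below, $v$ runs over the elliptic vertices. We have $\sum n_v=\dim\Mbar_\Gamma=n-r$. By Sec.~\ref{sec:lowgenus}, the representation
\[V_\Gamma=\Bigl(\bigotimes_v\rho_{f_v}\Bigr)(-r)\]
is a subspace of $\H^{n-r}(\Mbar_\Gamma)(-r)$. It is pure of weight $n+r<2n$, and its largest Hodge--Tate weight is $n$, with multiplicity one. Let $S_\Gamma$ be the unique irreducible constituent of $V_\Gamma$ with $\gr^nS_\Gamma\neq0$.

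\begin{lm}\label{lm:inject}
The direct sum of the $V_\Gamma$, over all test graphs of genus $g$, embeds into $\bigoplus_rE_1^{-r,n+r}$.
\end{lm}
\begin{proof}
Distinct labelings of a stable graph give linearly independent subspaces, which its automorphisms permute. So we must only check that an automorphism preserving the labels acts trivially on $V_\Gamma\otimes\det E(\Gamma)$. It fixes the elliptic vertices, and hence the edges between them. Every other edge has exactly one half-edge at an elliptic vertex. So the sign by which it acts on $V_\Gamma$ equals its sign on the edges.
\end{proof}

\begin{lm}\label{lm:closed}
For every test graph $\Gamma$ we have $\gr^n(d_1V_\Gamma)=0$.
\end{lm}
\begin{proof}
We treat each edge $e$ separately. The Gysin map changes only the factors at the ends of $e$. To reach the Hodge--Tate weight $n$, each remaining factor $\rho_{f_u}$ must contribute $n_u$, and the new vertex must contribute the dimension of its moduli stack.

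Suppose first that $e$ joins two elliptic vertices $v$ and $w$, and put $k=n_v+n_w$. The new vertex has moduli stack $\Mbar_{2,k-2}$, of dimension $k+1$. So its contribution lies in $\H^{k+1,1}(\Mbar_{2,k-2})$, which is dual to $\H^{0,k}(\Mbar_{2,k-2})$. As $k$ is even, this group is zero by Lemma \ref{lm:genus2}.

Now suppose that $e$ joins an elliptic vertex $v$ to a tripod. In $\Gamma/e$ the vertex $v$ has a set $J$ of $n_v+1$ half-edges. Before passing to coinvariants, the Gysin map lands in
\[W=\H^{n_v+2}(\Mbar_{1,J})\otimes\Bigl(\bigotimes_{u\neq v}\rho_{f_u}\Bigr)\otimes\det E(\Gamma/e)\,(1-r).\]
The group $A$ of automorphisms of $\Gamma/e$ that fix every vertex acts on $W$, and it is enough to show that $(\gr^nW)_A=0$.

Let $\chi\colon A\to\{\pm1\}$ be the product of the sign on edges and the sign on the half-edges at elliptic vertices. By \eqref{eq:hook}, the representation $\gr^nW$ is a sum of copies of $\std_J\otimes\chi$. Now $\std_J$ is a quotient of the permutation representation on $J$. So it suffices to show that each element of $J$ is fixed by some $\alpha\in A$ with $\chi(\alpha)=-1$.

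The character $\chi$ is $-1$ on the reversal of a loop at $v$, and on the exchange of two parallel edges between elliptic vertices. By condition (3) there are three cases.
\begin{itemize}
\item The tripod has three edges to $v$. Then $\Gamma/e$ has two loops at $v$, and each element of $J$ is fixed by one of the two reversals.
\item The tripod has two edges to $v$ and one to an adjacent vertex $w$. Then $\Gamma/e$ has a loop at $v$ and two edges from $v$ to $w$. Each element of $J$ is fixed by the reversal or by the exchange.
\item The tripod has one edge to $v$ and two to an adjacent vertex $w$. Then $\Gamma/e$ has three edges from $v$ to $w$, and each element of $J$ is fixed by one of the three exchanges.\qedhere
\end{itemize}
\end{proof}

\begin{prop}\label{prop:constituents}
The semisimplification of $Q^n(\Mct)\otimes\Qbar_p$ contains $\bigoplus_\Gamma S_\Gamma$, where $\Gamma$ runs over the test graphs of genus $g$.
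\end{prop}
\begin{proof}
By Lemma \ref{lm:inject} we may regard $V=\bigoplus_\Gamma V_\Gamma$ as a subspace of $E_1$ in total degree $n$. By Lemma \ref{lm:closed}, no $S_\Gamma$ is a constituent of $d_1V$. So $V\cap\ker d_1$ contains each of them with the same multiplicity as $V$.

The differentials arriving in total degree $n$ start from subquotients of the groups $\H^{n-r-2}(\Mbar_{\Gamma'})(-r-1)$, whose Hodge--Tate weights are at most $n-1$. Thus the $S_\Gamma$ survive to $E_2$ with their multiplicities, and they occur in $\H^n(\Mct)$. By Prop.~\ref{prop:HT}, none of them occurs in $\N^n(\Mct)$.
\end{proof}

\subsection{Cohomological invariants from test graphs}
To work over $\RR$ we need one more lemma.

\begin{lm}\label{lm:odd}
Complex conjugation $c$ has both eigenvalues $1$ and $-1$ on $S_\Gamma$.
\end{lm}
\begin{proof}
Let $G\subset\prod_v\mathrm{GL}_2(\Qbar_p)$ be the Zariski closure of the image of $\prod_v\rho_{f_v}$, and let $\overline G$ be its image in $\prod_v\mathrm{PGL}_2(\Qbar_p)$. The group $\overline G$ surjects onto each factor, and the factors are simple and nonabelian. By Goursat's lemma, $\overline G$ projects isomorphically onto a product of some of them. As $c$ is nontrivial in every factor, its conjugates generate $\overline G$.

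The elements of $G$ acting on $S_\Gamma(r)$ by scalars form a normal subgroup, which contains the kernel of $G\to\overline G$. If it contained $c$ it would be all of $G$, and $S_\Gamma$ would be one-dimensional. By class field theory, a character of $\Gal(\Qbar/\QQ)$ of Hodge--Tate weight $n$ is a finite order twist of $\Qbar_p(-n)$, so it is pure of weight $2n$. But $S_\Gamma$ is pure of weight less than $2n$.
\end{proof}

We now prove Thm.~\ref{thm:curves} in a more precise form.

\begin{thm}\label{thm:main}
Let $\bfk$ be an algebraically closed field of characteristic zero, or the field $\RR$. Put $h=2T(g)$ in the first case and $h=T(g)$ in the second. Then $\Inv^{3g-3}(\Mct,\QQ/\ZZ)$ has a subgroup $I\simeq(\QQ/\ZZ)^h$ such that:
\begin{enumerate}
\item every nonzero element of $I$ is induced by an \'etale cohomology class which is not supported on any divisor;
\item the group $I$ injects into the invariants of $\Mcal_g$, and contains no nonzero constant;
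\item if $\bfk$ is algebraically closed or $\ell=2$, then $I_\ell\simeq(\ZZ/\ell\ZZ)^h$ is a subgroup of $\Inv^{3g-3}(\Mct,\K_\ell)$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $p$ be any prime. By Prop.~\ref{prop:constituents} and Lemma \ref{lm:odd}, both eigenspaces of $c$ on $Q^n(\Mct)$ have dimension at least $T(g)$. Lemmas \ref{lm:corank} and \ref{lm:field} then give a subgroup $(\QQ_p/\ZZ_p)^h$ induced by \'etale classes. Let $I$ be the sum of these subgroups over all $p$.

Point (1) and the injectivity in (2) follow from Sec.~\ref{sec:inv}. Evaluation at a $\bfk$-point maps the divisible group $I$ to $\H^n(\bfk,\QQ/\ZZ(n-1))$, which is killed by $2$. So this evaluation is zero, and $I$ contains no nonzero constant. Point (3) is \eqref{eq:torsion}.
\end{proof}

Together with Lemmas \ref{lm:small} and \ref{lm:large}, this proves Thm.~\ref{thm:curves}. In the setting of \cite{JP} we obtain the following.

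\begin{cor}\label{cor:real}
Let $\bfk=\RR$ and $g\geq29$. The $\K_2^\bullet(\RR)$-modules $\Inv^\bullet(\Mct,\K_2)$ and $\Inv^\bullet(\Mcal_g,\K_2)$ are not free, and neither can be generated by fewer than $T(g)\geq g^{(1-o(1))g}$ elements.
\end{cor}
\begin{proof}
The ring $\K_2^\bullet(\RR)$ is the principal ideal domain $\mathbb F_2[\varepsilon]$, where $\varepsilon=\{-1\}$. An element $x\in I_2$ has the form $2y$ with $y\in I$. So $\{-1\}x=2\{-1\}y=0$ in $\Inv^{n+1}(\Mct,\QQ/\ZZ)$, and $\varepsilon x=0$ by \eqref{eq:torsion}. Hence both modules contain $(\mathbb F_2[\varepsilon]/\varepsilon)^{T(g)}$. Over a principal ideal domain, a submodule never needs more generators than the module itself.
\end{proof}

\end{document}
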